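\documentclass[reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amssymb,amsfonts}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb{R}}
\def\e{\varepsilon}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cG{\mathcal{G}}
\def\cC{\mathcal{C}}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[The axisymmetric Navier-Stokes equations]{Type I strain and vorticity criteria for the axisymmetric 3D Navier-Stokes equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that an axisymmetric suitable weak solution of the 3D incompressible Navier-Stokes equations is regular up to time $0$ if its radial velocity satisfies the one-sided bound $u^r\ge -G(r/|t|+|t|^{-1/2})$, where $G$ is arbitrarily large. In particular, no singularity can form while $|\nabla u|\le G/|t|$. We also prove regularity when the azimuthal vorticity is $O\big(|t|^{-1}(\log\log(1/|t|))^{1/100}\big)$. The hypotheses allow the local Reynolds number to diverge at a power rate, and they involve no self-similar structure. The results extend the Type I theorems of Chen-Strain-Tsai-Yau \cite{CSTY} and Koch-Nadirashvili-Seregin-\v{S}ver\'ak \cite{KNSS}, and they apply to flows in a pipe with the no-slip condition.
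\end{abstract}
\maketitle

\section{Introduction and main results}

We study the local regularity of solutions to the three-dimensional incompressible Navier-Stokes equations
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u-\Delta u+\nabla p=0,\qquad \operatorname{div}u=0,
\end{equation}
in the unit parabolic cylinder $Q=(-1,0)\times B$. Let $(r,\theta,x_3)$ be cylindrical coordinates and write $u=u^re_r+u^\theta e_\theta+u^3e_3$. The solution is called axisymmetric if $u^r$, $u^\theta$, $u^3$, and $p$ do not depend on $\theta$. Its azimuthal vorticity is $\omega^\theta=\partial_3u^r-\partial_ru^3$.

The $\e$-regularity criteria of Caffarelli, Kohn, and Nirenberg \cite{CKN}, and their boundary counterparts in \cite{Se02,SSS} and in the work of Dong and Wang \cite{DW}, give regularity when a scale invariant quantity is small. The question behind them is which \emph{large} bounds still prevent a singularity. For axisymmetric flows, these criteria leave the axis as the only possible location of singular points, both in the interior and on a no-slip wall. On the axis, the basic result without smallness is the following.

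\begin{theorem}[Chen-Strain-Tsai-Yau \cite{CSTY}, Koch-Nadirashvili-Seregin-\v{S}ver\'ak \cite{KNSS}, Seregin-\v{S}ver\'ak \cite{SS}]\label{thm0}
If $(u,p)$ is an axisymmetric suitable weak solution in $Q$ and $|u|\le G|t|^{-1/2}$ for some constant $G$, then the origin is a regular point.
\end{theorem}

This was extended to other scale invariant bounds in \cite{LZ,Se20}, and to bounds which exceed them by a power of a double logarithm in \cite{Pan,CTZ}. Recently Zhang proved regularity under the one-sided condition $u^r\ge -G|t|^{-1/2}$ for solutions with bounded $ru^\theta$; we quote this from the account in \cite{CIV2}. All of these hypotheses keep the Reynolds number of the inflow bounded, or nearly so.

There is a second meaning of ``Type I'', the one used for the Euler equations:
\begin{equation}\label{euler}
|\nabla u|\le G/|t|.
\end{equation}
It is much less restrictive. A flow with length scale $\ell(t)\gg|t|^{1/2}$ and velocity $\ell(t)/|t|$ satisfies \eqref{euler}, although its Reynolds number $\ell(t)^2/|t|$ may diverge like a power of $|t|$. Constantin, Ignatova, and Vicol \cite{CIV1} recently proved regularity for axisymmetric solutions which obey bounds governed by such an Euler length, and they treated an anisotropic regime in \cite{CIV2}. To our knowledge, it has not been known whether \eqref{euler} alone excludes a singularity when $G$ is large.

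We show that it does. In fact, a lower bound on the single entry $u^r/r$ of the strain is enough.

\begin{theorem}\label{thm1}
Let $(u,p)$ be an axisymmetric suitable weak solution to \eqref{NS} in $Q$. If for some constant $G$,
\begin{equation}\label{hyp1}
u^r(t,x)\ge -G\Big(\frac{r}{|t|}+\frac1{|t|^{1/2}}\Big)\quad\text{a.e. in }Q,
\end{equation}
then $u$ is regular in $\overline{Q(1/2)}$.
\end{theorem}

Condition \eqref{hyp1} is implied by the hypothesis of Theorem \ref{thm0}, by Zhang's condition, and by \eqref{euler}, since $|u^r|/r\le|\nabla u|$. It places no restriction on $u^3$, on $u^\theta$, or on the outflow.

Our second result involves only the azimuthal vorticity, and it goes beyond the Type I rate.

\begin{theorem}\label{thm2}
Let $(u,p)$ be an axisymmetric suitable weak solution to \eqref{NS} in $Q$. If for some constant $G$,
\begin{equation}\label{hyp2}
|\omega^\theta(t,x)|\le \frac{G}{|t|}\Big(\log\log\frac{100}{|t|}\Big)^{1/100}\quad\text{a.e. in }Q,
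\end{equation}
then $u$ is regular in $\overline{Q(1/2)}$.
\end{theorem}

Together with boundary partial regularity, the two theorems give lower bounds for blow-up rates. The pipe below is the setting of the numerical study \cite{Hou}.

\begin{corollary}\label{cor}
Let $u$ be an axisymmetric strong solution of finite energy on $(0,T^*)$, either in $\R^3$ or in the periodic pipe $\{r<1,\ x_3\in\R/\mathbb Z\}$ with $u=0$ on the wall. If $\|u(t)\|_{L_\infty}$ is unbounded as $t\uparrow T^*<\infty$, then
$$
\limsup_{t\uparrow T^*}\,(T^*-t)\Big\|\Big(\frac{u^r}{r}\Big)_-\Big\|_{L_\infty}=\infty,\qquad
\limsup_{t\uparrow T^*}\frac{(T^*-t)\|\omega^\theta\|_{L_\infty}}{\big(\log\log\frac1{T^*-t}\big)^{1/100}}=\infty .
$$
\end{corollary}

\begin{remark}
Theorem \ref{thm1} cannot be deduced from the equation for the circulation $ru^\theta$ alone. For $G>1/2$, the collapsing Burgers vortex (cf. \cite{Mo})
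$$
u=\frac G{|t|}(-re_r+2x_3e_3)+\frac1r\Big(1-e^{-(2G-1)r^2/(4|t|)}\Big)e_\theta
$$
solves \eqref{NS} and satisfies \eqref{hyp1}, and its circulation does not decay at the singularity. It is not a suitable weak solution, because the strain is imposed from outside and the local energy is unbounded. One has to show that the flow cannot generate such a strain by itself.
\end{remark}

\begin{remark}
We do not settle the regularity problem for axisymmetric flows. Our theorems also say nothing about a point where the axis meets a no-slip wall. As far as we know, regularity at such a point is open even without swirl; see \cite{Kang}.
\end{remark}

The proofs are carried out in similarity variables, in which \eqref{hyp1} says that the radial velocity is at least $-G(1+r)$. This bounds the source of $\omega^\theta/r$ and essentially confines it to a tube of unit radius around the axis. A ball of radius $R$ therefore contains only an amount $O(R)$ of this quantity, as long as the flow does not collect it from far away. If this amount is spread out, it induces a velocity much smaller than $R$. If it is concentrated in a thin ring of radius $R$, it induces a velocity of exactly the order $R$, so the count is borderline.

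The main step is to exclude such rings. Using a maximal function, we select points of the axis near which the vorticity is sparse. We show that around their trajectories the velocity grows at most linearly for a long time, and we use \eqref{hyp1} once more to see that these trajectories keep covering most of the axis. Newly created vorticity thus stays near the axis until it has been damped. It follows that the inflow at large distances is slower than the similarity scaling. Then the circulation decays and an $\e$-regularity criterion applies.

Several tools are borrowed. The $L_q$ estimates for $\omega^\theta/r$ go back to Ladyzhenskaya \cite{La} and Ukhovskii and Yudovich \cite{UY}. For the maximum principle for the circulation, see \cite{CL}; its decay is the mechanism in \cite{CSTY,Pan}, and Lemma \ref{lem5} is close in content to Zhang's theorem. Lemma \ref{lem3} is a variant of the Biot-Savart estimates in \cite{FS}. Following trajectories to remove large-scale drift is an idea used in \cite{CV}, and the localization follows \cite{NP}.

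Section \ref{sec2} fixes the notation and reduces the problem to a system in similarity variables. Theorem \ref{thm1} is proved in Section \ref{sec3} and Theorem \ref{thm2} in Section \ref{sec4}. Appendix \ref{app} contains the proof of Corollary \ref{cor}. The letter $N$ denotes a constant whose value can change between occurrences. It may depend on the number $K$ introduced in Section \ref{secloc}, and any further dependence is indicated.

\section{Preliminaries}\label{sec2}

\subsection{Notation}
We write $B(\hat x,\rho)$ for the open ball, $Q(\hat z,\rho)=(\hat t-\rho^2,\hat t)\times B(\hat x,\rho)$ for $\hat z=(\hat t,\hat x)$, and $B(\rho)=B(0,\rho)$, $B=B(1)$, $Q(\rho)=Q(0,\rho)$. Put
$$
\Delta_\pm=\Delta\pm\frac2r\partial_r,\qquad b=u^re_r+u^3e_3,\qquad V=\frac{u^\theta}r,\qquad \Omega=\frac{\omega^\theta}r .
$$
Wherever $u$ is smooth in $x$, so are $V$, $\Omega$, and $u^r/r$, and
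\begin{equation}\label{VO}
\partial_tV+b\cdot\nabla V+2\frac{u^r}rV-\Delta_+V=0,\qquad
\partial_t\Omega+b\cdot\nabla\Omega-\Delta_+\Omega=\partial_3(V^2).
\end{equation}

\subsection{Suitable weak solutions}
A pair $(u,p)$ is a suitable weak solution in $Q$ if $u\in L^t_\infty L^x_2(Q)$, $\nabla u\in L_2(Q)$, $p\in L_{3/2}(Q)$, the equations \eqref{NS} hold in the sense of distributions, and
$$
2\int_Q|\nabla u|^2\psi\,dz\le\int_Q\big\{|u|^2(\partial_t\psi+\Delta\psi)+(|u|^2+2p)u\cdot\nabla\psi\big\}\,dz
$$
for all nonnegative $\psi\in C_0^\infty(Q)$. A point of $(-1,0]\times B$ is regular if $u$ is essentially bounded in a relative neighborhood of it, and singular otherwise. We use three known facts.
\begin{enumerate}
\item[(a)] The singular set is relatively closed and has zero one-dimensional parabolic Hausdorff measure \cite{CKN,LS}. For an axisymmetric solution it therefore lies on the axis.
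\item[(b)] Near a regular point, all spatial derivatives of $u$ are bounded and H\"older continuous, up to $t=0$ \cite[Lemma 2.2]{ESS}.
\item[(c)] If $u\in L^t_4L^x_6(Q(\hat z,\rho))$ for some $\rho>0$, then $\hat z$ is regular \cite[Theorem 1.1]{GKT}.
\end{enumerate}

\subsection{Localization and similarity variables}\label{secloc}
Both theorems are proved by contradiction. From now on we suppose that $u$ has a singular point in $\overline{Q(1/2)}$.

The singular points in $[-1/2,0]\times\overline{B(3/4)}$ form a compact set, whose projections to the $t$-axis and to the $x_3$-axis are null by (a). Choose $t_1\in(-1/2,-1/4)$, numbers $a_\pm$ with $\pm a_\pm\in(1/2,5/8)$, and $\delta\in(0,1/16)$ so that this set has no point with $t=t_1$ or with $|x_3-a_\pm|\le\delta$. Let
$$
\cC=\{r<1/8,\ a_--\delta<x_3<a_++\delta\},\qquad \cC'=\{r<1/16,\ a_-<x_3<a_+\}.
$$
Let $t_*\in(t_1,0]$ be the first time after $t_1$ at which $\overline\cC$ contains a singular point, and let $z_*\in\{t_*\}\times\cC'$ be such a point. By (b), the spatial derivatives of $u$ are continuous in $[t_1,t_*)\times\overline\cC$ and bounded in $[t_1,t_*)\times(\cC\setminus\cC')$.

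The same holds for $\Psi=r^{-2}\int_0^ru^3\rho\,d\rho$. Near the two ends of $\cC$ this is clear from the formula, and for $r\ge1/16$ it then follows from $\partial_r(r^2\Psi)=ru^3$ and $\partial_3(r^2\Psi)=-ru^r$. Take axisymmetric functions $\zeta,\zeta_1\in C_0^\infty(\cC)$ with values in $[0,1]$ such that $\zeta=1$ on $\cC'$ and $\zeta_1=1$ near the support of $\zeta$. The field
$$
\tilde b=\curl(\zeta_1\Psi re_\theta)
$$
is divergence free, compactly supported, and equal to $b$ near the support of $\zeta$. Moreover, $\tilde b$ is bounded outside $\cC'$, and $\curl\tilde b-\zeta\omega^\theta e_\theta$ is bounded everywhere. The functions $\zeta V$ and $\zeta\Omega$ satisfy \eqref{VO} in $[t_1,t_*)\times\R^3$, with $\tilde b$ in place of $b$ and with additional bounded right-hand sides supported in $\cC$.

Now set $\tau=t_*-t$, $s=-\log\tau$, $y=x/\sqrt\tau$, and
$$
U=\tau^{1/2}\,\tilde b,\qquad v=\tau\,\zeta V,\qquad w=\tau^{3/2}\zeta\Omega .
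$$
These are functions of $(s,y)\in[s_0,\infty)\times\R^3$, where $s_0=-\log(t_*-t_1)>0$. Unless stated otherwise, $r$ now denotes the distance from $y$ to the axis. Let
$$
\Gamma=r^2v,\qquad \cD=\partial_s+\big(U+\tfrac12y\big)\cdot\nabla,\qquad \cE=|w|^{3/2}+|w|^3+v^2 .
$$
Then $\operatorname{div}U=0$ and
\begin{gather}
\cD v+v+2\frac{U^r}rv-\Delta_+v=f,\qquad \cD\Gamma-\Delta_-\Gamma=r^2f,\label{eqv}\\
\cD w+\tfrac32w-\Delta_+w=\partial_3(v^2)+g .\label{eqw}
\end{gather}
The functions $U,v,w,f,g$ are supported in $\{|y|\le e^{s/2}\}$. There is a constant $K\ge1$, depending on the solution, such that
\begin{gather}
|f|\le Ke^{-2s},\qquad |g|\le Ke^{-5s/2},\qquad |\curl U-rwe_\theta|\le K,\label{force}\\
\Big|U(y)-\frac1{4\pi}\int\frac{(rwe_\theta)(\xi)\times(y-\xi)}{|y-\xi|^3}\,d\xi\Big|\le Ke^{-s/2},\label{BS}\\
|U(s_0,\cdot)|+|v(s_0,\cdot)|+\int\cE(s_0,y)\,dy\le K,\qquad |\Gamma|\le K.\label{data}
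\end{gather}
The last bound follows from the maximum principle in $\{r>0\}$, because $\Gamma$ vanishes on the axis and $|r^2f|$ is bounded by a multiple of $e^{-s}$.

On the axis, $U$ is parallel to $e_3$. An \emph{axis trajectory} is a solution $Y(s)$ of $\dot Y=U(s,Y)+Y/2$ which lies on the axis. Exactly one passes through each axis point at each time, and
\begin{equation}\label{traj}
\cD(y-Y)=U(s,y)-U(s,Y)+\tfrac12(y-Y).
\end{equation}
For a point $Y$ of the axis and $R>0$, we put
$$
\phi_{R,Y}(y)=\big(1+|y-Y|^2/R^2\big)^{-1}.
$$

\section{Proof of Theorem \ref{thm1}}\label{sec3}

We work with two conditions. For $G\ge1$, the first one is
\begin{equation}\label{one}
U^r(s,y)\ge-G(1+r)\quad\text{for all }y .
\end{equation}
For $L\ge4$, the second one is
\begin{equation}\label{HL}
|U(s,y)-U(s,Y)|\le\tfrac14\big(L+|y-Y|\big)\quad\text{for all $y$ and all points $Y$ of the axis}.\tag{$H_L$}
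\end{equation}
Taking for $Y$ the projection of $y$ to the axis, we see that \eqref{HL} implies $|U^r|\le(L+r)/4$. We will show that \eqref{one} implies \eqref{HL} for some $L$, and that \eqref{HL} contradicts the choice of $z_*$. The first five lemmas are also used in Section \ref{sec4}, so their constants $N$ are independent of $G$ and $L$.

\begin{lemma}\label{lem1}
If \eqref{one} holds on $[s_0,s_1]$, then $|v|\le NG^2(1+r)^{-2}$ on $[s_0,s_1]$.
\end{lemma}
\begin{proof}
Let $h=r^2-2Gr^3$ for $r\le r_0:=1/(3G)$. There $r^2/3\le h\le r^2$, $0\le h'\le2r$, and $-\Delta_-h=6Gr$. Hence
$$
(\cD-\Delta_-)h\ge6Gr-2Gr(1+r)\ge r^2 .
$$
By \eqref{eqv}, \eqref{force}, \eqref{data}, and the comparison principle, $|\Gamma|\le27KG^2h$ for $r\le r_0$. Since also $|v|\le K/r^2$, the lemma follows.
\end{proof}

We call a positive axisymmetric function $\varphi(s,y)$, which is $C^1$ in $s$ and smooth in $y$, a \emph{$\kappa$-weight} if
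$$
|\nabla\varphi|\le\varphi,\qquad \cD\varphi+\Delta_-\varphi\le\kappa\varphi .
$$
We also put $q=r^{-1}(1+r)^{-5/2}$. Note that $(1+r)q$ is integrable over each plane $\{y_3=\text{const}\}$.

\begin{lemma}\label{lem2}
Suppose that \eqref{one} holds and $|v|\le\eta(1+r)^{-7/4}$ on $[s_1,s_2]$. Let $\varphi\le1$ be the infimum of a family of $\kappa$-weights. Then
\begin{align*}
\int\varphi\cE\,dy\Big|_{s_2}&\le e^{(\kappa-\frac12)(s_2-s_1)}\int\varphi\cE\,dy\Big|_{s_1}\\
&\quad+N\int_{s_1}^{s_2}e^{(\kappa-\frac12)(s_2-s)}\Big\{(G\eta^2+\eta^6)\int\varphi q\,dy+e^{-2s}\Big\}\,ds .
\end{align*}
\end{lemma}
\begin{proof}
First let $\varphi$ be a single $\kappa$-weight, and let $\Phi\ge0$ be axisymmetric with compact support. We have $\operatorname{div}(U+y/2)=3/2$ and
$$
-\int\varphi\,\Delta_+\Phi\,dy=-\int\Phi\,\Delta_-\varphi\,dy+4\pi\int_{\{r=0\}}\varphi\Phi\,dy_3 .
$$
Therefore
$$
\frac d{ds}\int\varphi\Phi\le\Big(\kappa+\frac32\Big)\int\varphi\Phi+\int\varphi\,(\cD-\Delta_+)\Phi .
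$$
We apply this with $\Phi=v^2$, $|w|^3$, and $|w|^{3/2}$, approximating the last one by $(w^2+\e^2)^{3/4}-\e^{3/2}$. By \eqref{eqv}, \eqref{eqw}, and \eqref{one},
\begin{align*}
\frac d{ds}\int\varphi v^2&\le\Big(\kappa-\frac12\Big)\int\varphi v^2+\int\varphi\Big\{-2|\nabla v|^2+4G\frac{1+r}rv^2+2|vf|\Big\},\\
\frac d{ds}\int\varphi|w|^3&\le(\kappa-3)\int\varphi|w|^3+\int\varphi\big\{-6|w||\nabla w|^2+3|w|w\,(\partial_3(v^2)+g)\big\},\\
\frac d{ds}\int\varphi|w|^{3/2}&\le\Big(\kappa-\frac34\Big)\int\varphi|w|^{3/2}+\int\varphi\,|w|^{1/2}\Big\{3|v||\nabla v|+\frac32|g|\Big\}.
\end{align*}
In the second line, integration by parts and $|\nabla\varphi|\le\varphi$ give
$$
3\int\varphi|w|w\,\partial_3(v^2)\le\int\varphi\big\{6|w||\nabla w|v^2+3w^2v^2\big\}\le\int\varphi\big\{6|w||\nabla w|^2+|w|^3+Nv^6\big\}.
$$
In the third line we use $3|w|^{1/2}|v||\nabla v|\le|\nabla v|^2+\frac18|w|^{3/2}+Nv^6$. We apply Young's inequality to the terms with $f$ and $g$, and note that $(1+r)v^2/r\le\eta^2q$ and $v^6\le\eta^6q$. Adding the three inequalities, we get
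\begin{equation}\label{diff}
\frac d{ds}\int\varphi\cE\le\Big(\kappa-\frac12\Big)\int\varphi\cE+N\int_{\{|y|\le e^{s/2}\}}\varphi\big\{(G\eta^2+\eta^6)q+f^2+|g|^{3/2}+|g|^3\big\}.
\end{equation}

If $\varphi_1,\dots,\varphi_k$ are $\kappa$-weights, then so is $(\sum_i\varphi_i^{-n})^{-1/n}$, because this is an increasing, concave, and $1$-homogeneous function of $(\varphi_1,\dots,\varphi_k)$. Letting $n\to\infty$, we obtain the integrated form of \eqref{diff} for $\min_i\varphi_i$. An infimum of continuous functions equals the infimum of a countable subfamily, so by dominated convergence the integrated form holds for any infimum. Finally, \eqref{force} gives $\int(f^2+|g|^{3/2}+|g|^3)\,dy\le Ne^{-2s}$.
\end{proof}

For an axisymmetric set $S$ and a fixed time, define
$$
I_S(y)=\int_S\frac{(r|w|)(\xi)}{|y-\xi|^2}\,d\xi .
$$

\begin{lemma}\label{lem3}
Suppose that $S\subset\{r\le\rho\}$ and $\int_S\cE\le\mu$. Then
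\begin{enumerate}
\item[(i)] $I_S\le N(\mu\rho)^{1/2}$;
\item[(ii)] $I_S(y)\le N\mu^{2/3}(\rho/h)^{1/3}$ if $\dist(y,S)\ge h$;
\item[(iii)] $I_S\le NP^{1/4}\mu^{1/2}\rho^{1/4}$ if $r|w|\le P$.
\end{enumerate}
Moreover, if $Y$ is on the axis and $\int\phi_{R',Y}\cE\le MR'$ for all $R'\ge R$, then for $|y-Y|\le R$,
\begin{equation}\label{osc}
|U(y)-U(Y)|\le N\sup I_{B(Y,2R)}+N(MR)^{2/3}+Ne^{-s/2}.
\end{equation}
\end{lemma}
\begin{proof}
Let $r_y$ and $r$ be the radial coordinates of $y$ and $\xi$, and let $d_\pm^2=(r_y\pm r)^2+(y_3-\xi_3)^2$. The integral of $|y-\xi|^{-2}$ over the angle of $\xi$ equals $2\pi/(d_-d_+)$, and $d_+\ge r$. Thus
$$
I_S(y)\le2\pi\iint_S\frac{|w|}{d_-}\,r\,dr\,d\xi_3 .
$$
By H\"older's inequality with $|w|^{3/2}\le\cE$, the region $d_-\ge h$ contributes at most $N\mu^{2/3}(\rho/h)^{1/3}$. This proves (ii). By H\"older's inequality with $|w|^3\le\cE$, the region $d_-<h$ contributes at most $N\mu^{1/3}\rho^{2/3}h^{1/3}$. It contributes at most $NPh$ if $r|w|\le P$. Optimizing in $h$ gives (i) and (iii).

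For \eqref{osc} we use \eqref{BS}. When $|\xi-Y|\ge2|y-Y|$, the kernels at $y$ and at $Y$ differ by at most $N|y-Y||\xi-Y|^{-3}$. By (ii), the shell $B(Y,2^{j+1}R)\setminus B(Y,2^jR)$, $j\ge1$, therefore contributes at most $N2^{-j}(M2^jR)^{2/3}$. Summing over $j$ completes the proof.
\end{proof}

\begin{lemma}\label{lem4}
Suppose that \eqref{one} and \eqref{HL} hold on $[s_0,s_1]$. Then for every axis trajectory $Y$ and every $R\ge L$, the function $\phi_{R,Y(s)}$ is a $\frac14$-weight on $[s_0,s_1]$, and
$$
\int\phi_{R,Y(s)}\cE\,dy\le NG^{12}R\qquad\text{for }s\in[s_0,s_1].
$$
\end{lemma}
\begin{proof}
Write $\phi=\phi_{R,Y(s)}$ and $\tilde y=y-Y(s)$. By \eqref{traj} and \eqref{HL},
$$
\tilde y\cdot\cD\tilde y\ge\tfrac14|\tilde y|^2-\tfrac14R|\tilde y|\ge-R^2/16,
$$
so $\cD\phi\le\phi/8$. A direct computation gives $|\nabla\phi|\le\phi/R$ and $\Delta_-\phi\le2\phi/R^2\le\phi/8$. Since $\int\phi q\,dy\le NR$, the estimate follows from Lemmas \ref{lem1} and \ref{lem2} and \eqref{data}.
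\end{proof}

\begin{lemma}\label{lem5}
Suppose that for every sufficiently large $s_*$ there is $L\in[4,(\log s_*)^{1/3}]$ such that \eqref{HL} holds on $[s_0,s_*]$. Then $z_*$ is a regular point.
\end{lemma}
\begin{proof}
\emph{Step 1: decay of the circulation.} On $[s_0,s_*]$ we have $U^r+r/2\ge(r-L)/4$, and \eqref{one} holds with $G=L$. Put $\alpha=\frac12e^{-2L^2}$. Define a $C^1$, piecewise $C^2$ function $H(r)$ by $H(0)=0$ and
$$
H'(r)=re^{-Lr}\quad\text{for }r\le2L,\qquad H'(r)=2Le^{-2L^2}\quad\text{for }r\ge2L .
$$
Then $\alpha\min(r,r^2)\le H\le\min(r,r^2)$. For $r<2L$ we have $-\Delta_-H=LH'$, so $(\cD-\Delta_-)H\ge\frac34LH'$. For $r>2L$ we have $(\cD-\Delta_-)H\ge rH'/8$. In both cases $(\cD-\Delta_-)H\ge2\alpha r$. Hence $\Phi=K\alpha^{-1}e^{-\alpha(s-s_0)}H$ satisfies
$$
(\cD-\Delta_-)\Phi\ge Kre^{-\alpha(s-s_0)}\ge|r^2f| ,
$$
and $|\Gamma|\le\Phi$ by comparison. This gives $|v|\le N\alpha^{-1}e^{-\alpha(s-s_0)}(1+r)^{-1}$. Interpolating with Lemma \ref{lem1}, we get
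$$
|v|\le NL^{3/2}\alpha^{-1/4}e^{-\alpha(s-s_0)/4}(1+r)^{-7/4}.
$$
If $s_*$ is large, then $\alpha\ge s_*^{-1/4}$, and so $|v|\le e^{-\sqrt{s_*}}(1+r)^{-7/4}$ on $[s_*/2,s_*]$.

\emph{Step 2: the inflow becomes small.} We apply Lemma \ref{lem2} on $[s_*/2,s_*]$, using Lemma \ref{lem4} at the initial time. For large $s_*$, all $R\ge L$, and all points $Y$ of the axis,
$$
\int\phi_{R,Y}\cE(s_*,y)\,dy\le N\big(L^{12}e^{-s_*/8}+Le^{-2\sqrt{s_*}}+e^{-s_*}\big)R\le e^{-\sqrt{s_*}}R .
$$
Use \eqref{osc} and Lemma \ref{lem3}(i), with $R=L+r$ and with $Y$ the projection of $y$ to the axis. We obtain $|U^r(s_*,y)|\le Ne^{-\sqrt{s_*}/2}(L+r)$. Since $s_*$ is arbitrary, there is $s_1$ such that
$$
|U^r|\le\tfrac1{100}(1+r)\qquad\text{for }s\ge s_1 .
$$

\emph{Step 3: conclusion.} For $s\ge s_1$, the function $\Phi=e^{-3s/4}r^{7/4}$ satisfies
$$
(\cD-\Delta_-)\Phi=\Big(\frac18+\frac74\frac{U^r}r+\frac7{16r^2}\Big)\Phi\ge\frac1{16}\Phi ,
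$$
while $|r^2f|\le K\Phi$. By comparison, $|\Gamma|\le N_1\Phi$ for some constant $N_1$. For the rest of the proof we return to the original variables, in which this bound reads
$$
|\zeta V|\le N_1\tau^{-1/8}r^{-1/4}.
$$
Thus $\zeta u^\theta\in L^t_4L^x_\infty$ and $\zeta V\in L_4$ up to the time $t_*$. Testing the equation for $\zeta\Omega$ with $\zeta\Omega$ gives
$$
\frac d{dt}\|\zeta\Omega\|_{L_2}^2\le N\|\zeta V\|_{L_4}^4+N\|\zeta\Omega\|_{L_2}.
$$
Hence $\curl\tilde b\in L^t_\infty L^x_2$ and $\tilde b\in L^t_\infty L^x_6$. It follows that $u\in L^t_4L^x_6((t_1,t_*)\times\cC')$, and $z_*$ is regular by (c).
\end{proof}

In the rest of this section we assume \eqref{hyp1}. Since $\tau\le|t|$ and $\tilde b$ is bounded outside $\cC'$, condition \eqref{one} holds for all $s\ge s_0$ after enlarging $G$. The constants $N$ may now depend on $G$. By Lemma \ref{lem1}, we may take $\eta=N$ in Lemma \ref{lem2}.

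The next lemma controls the flow near a trajectory which starts where the vorticity is sparse. It does not use \eqref{HL}.

\begin{lemma}\label{lem6}
For $T,\Lambda\ge1$ there is $A=A(T,\Lambda,G,K)\ge2$ with the following property. If $s_1\ge s_0$ and an axis trajectory $Y$ satisfies
\begin{equation}\label{good}
\int\phi_{\lambda,Y(s_1)}\cE(s_1,y)\,dy\le\Lambda\lambda\quad\text{for all }\lambda>0,
\end{equation}
then for all $s\in[s_1,s_1+T]$ and all $y$,
\begin{equation}\label{cone}
|U(s,y)-U(s,Y(s))|\le A(A^3+r)+|y_3-Y_3(s)| .
\end{equation}
\end{lemma}
\begin{proof}
Write $\tilde y_3=y_3-Y_3(s)$ and $\ell(y)=A^3+r+|\tilde y_3|/A$, so that the right-hand side of \eqref{cone} is $A\ell(y)$. The supremum over $y$ of the ratio of the two sides is continuous in $s$. It is therefore enough to prove \eqref{cone} with an extra factor $1/2$ at a time $s'\in[s_1,s_1+T]$, assuming that \eqref{cone} holds on $[s_1,s')$. This includes the case $s'=s_1$.

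For $\ell\ge A^3$, put
$$
\varrho^2=1+\frac{r^2}{\ell^2}+\frac{\tilde y_3^2}{A^2\ell^2},\qquad\psi=\varrho^{-2}.
$$
We use \eqref{one} in the radial direction and \eqref{cone} in the axial direction. Since $\ell(y)/\ell\le\sqrt3\,\varrho$,
$$
\cD\varrho^2\ge-2G\frac{r(1+r)}{\ell^2}-2\frac{|\tilde y_3|}{A\ell}\cdot\frac{\ell(y)}\ell\ge-(4G+4)\varrho^2 .
$$
Also $|\nabla\psi|\le\psi/\ell$ and $\Delta_-\psi\le2\psi/\ell^2$. Thus $\psi$ is a $(4G+5)$-weight. We have $\psi\le\phi_{A\ell,Y}$ and $\int\psi q\,dy\le NA\ell$. Lemma \ref{lem2} and \eqref{good} now show that at the time $s'$,
\begin{equation}\label{box}
\int_{C_\ell}\cE\,dy\le\Lambda_1A\ell\quad\text{for all }\ell\ge A^3,\qquad\text{where } C_\ell=\{r<\ell,\ |\tilde y_3|<A\ell\}.
\end{equation}
Here $\Lambda_1=N\Lambda e^{(4G+5)T}$ does not depend on $A$.

Fix $y$ and take $\ell=\ell(y)$, so that $y,Y\in C_\ell$ and $|y-Y|\le2A\ell$. We estimate $U(y)-U(Y)$ by \eqref{BS}. By \eqref{box} and Lemma \ref{lem3}(i), the set $C_{2\ell}$ contributes at most $N(\Lambda_1A)^{1/2}\ell$. For $j\ge1$, the set $S_j=C_{2^{j+1}\ell}\setminus C_{2^j\ell}$ has distance at least $2^{j-1}\ell$ from $C_\ell$. By Lemma \ref{lem3}(ii),
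$$
I_{S_j}(y)+I_{S_j}(Y)\le N(\Lambda_1A2^j\ell)^{2/3}.
$$
If $2^j\ge4A$, the difference of the kernels gains the factor $NA2^{-j}$. Hence all the sets $S_j$ together contribute at most
$$
N\sum_{j\ge1}\min(1,A2^{-j})(\Lambda_1A2^j\ell)^{2/3}\le N(\Lambda_1A^2\ell)^{2/3}\le N\Lambda_1^{2/3}A^{1/3}\ell ,
$$
where we used $\ell\ge A^3$. Altogether,
$$
|U(y)-U(Y)|\le N\big(\Lambda_1^{1/2}A^{1/2}+\Lambda_1^{2/3}A^{1/3}\big)\ell+N\le\tfrac12A\ell
$$
if $A$ is large enough in terms of $\Lambda_1$.
\end{proof}

We come to the main step. Only an arbitrarily small part of the bound in Lemma \ref{lem4} can come from points far from the axis.

\begin{lemma}\label{lem7}
For every $\e\in(0,1)$ there are $T,\ell_*\ge1$, depending only on $\e$, $G$, and $K$, with the following property. If $s_2\ge s_0+T$ and \eqref{HL} holds on $[s_0,s_2]$, then for all $R\ge L$ and all points $Y$ of the axis,
$$
\int_{\{r\ge\ell_*\}}\phi_{R,Y}\,\cE(s_2,y)\,dy\le\e R+N ,
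$$
where $N$ does not depend on $\e$ or $L$.
\end{lemma}
\begin{proof}
We will choose $T$, $\Lambda$, and $\ell_*$ in this order. Let $s_1=s_2-T$, and let $A=A(T,\Lambda,G,K)$ be given by Lemma \ref{lem6}. Identify the axis with $\R$, and let $Y_a$ be the axis trajectory with $Y_a(s_1)=a$. Denote by $\cG$ the closed set of those $a$ for which $Y_a$ satisfies \eqref{good}. Let $M=NG^{12}$ be the constant in Lemma \ref{lem4}.

\emph{Step 1: most points belong to $\cG$.} We claim that if $\Lambda\ge4M$, then
\begin{equation}\label{dens}
|J\setminus\cG|\le N|J|/\Lambda\quad\text{for every interval $J$ with }|J|\ge L .
\end{equation}
Let $\rho=|J|$ and $a\in J$, and evaluate $\cE$ at the time $s_1$. For $\lambda\ge\rho$, Lemma \ref{lem4} gives $\int\phi_{\lambda,a}\cE\le M\lambda$. Now let $\lambda<\rho$. Outside $B(a,\rho)$ we have $\phi_{\lambda,a}\le2(\lambda/\rho)^2\phi_{\rho,a}$, so this region contributes at most $2M\lambda$. The ball $B(a,\rho)$ lies in the ball $B^*$ of radius $2\rho$ centered at the midpoint of $J$. Put $h(y_3)=\int\cE1_{B^*}\,dy_1dy_2$. Then $\|h\|_{L_1}\le5M\rho$, and
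$$
\int_{B(a,\rho)}\phi_{\lambda,a}\cE\,dy\le\int\frac{h(y_3)}{1+(y_3-a)^2/\lambda^2}\,dy_3\le\pi\lambda\,\mathcal Mh(a),
$$
where $\mathcal M$ is the Hardy-Littlewood maximal operator. Thus $a\notin\cG$ implies $\pi\mathcal Mh(a)>\Lambda/2$, and \eqref{dens} follows from the weak type $(1,1)$ estimate. We take $\Lambda$ so large that $N/\Lambda<1$ in \eqref{dens}. Then the components of $\R\setminus\cG$, which we call gaps, have length at most $L$.

\emph{Step 2: the trajectories from $\cG$ keep covering most of the axis.} For $s\in[s_1,s_2]$, let
$$
\cG_s=\{Y_a(s):a\in\cG\},\qquad D=A^4e^{5GT},\qquad X_s=\{y_3\in\R:\dist(y_3,\cG_s)>D\}.
$$
We claim that
\begin{equation}\label{dens2}
|X_s\cap J|\le Ne^{5GT}|J|/\Lambda\quad\text{for every interval $J$ with }|J|\ge L .
\end{equation}
Let $\bar U(s,y_3)$ be the mean of $U^3$ over the disk $\{r<1\}$ at height $y_3$. By incompressibility and \eqref{one},
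$$
\partial_3\bar U=-2U^r|_{r=1}\le4G .
$$
If $a\in\cG$, then $|\bar U(s,Y_a)-U^3(s,Y_a)|\le2A^4$ by \eqref{cone}. Hence, for a gap $(a,a')$, the length $d=Y_{a'}-Y_a$ of its image satisfies
$$
\dot d\le\big(4G+\tfrac12\big)d+4A^4\le5G(d+A^4),
$$
and so $d(s)\le e^{5GT}(a'-a+A^4)$. Every point of $X_s$ lies in the image of a gap with $d(s)>2D$. For such a gap we have $a'-a>A^4$, and therefore $d(s)\le2e^{5GT}(a'-a)$.

On the other hand, by \eqref{HL}, the distance $d$ between any two axis trajectories satisfies $\dot d\ge(d-L)/4$. Thus $d(s_1)\le\max(L,d(s))$, and the preimage of $J$ at the time $s_1$ has length at most $|J|$. The gaps which meet this preimage lie in an interval of length $3|J|$. By \eqref{dens}, their total length is at most $N|J|/\Lambda$. This proves \eqref{dens2}.

\emph{Step 3: a weight which is small where the vorticity is created.} Extend $Y$ to an axis trajectory with $Y(s_2)=Y$, and write $\phi=\phi_{R,Y(s)}$. For $a\in\cG$, put
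$$
\chi_a=\ell_*^{-1}e^{5A(s_2-s)}\big(A^6+|y-Y_a(s)|^2\big)^{1/2}.
$$
By \eqref{traj} and \eqref{cone}, $|\cD(y-Y_a)|\le4A(A^6+|y-Y_a|^2)^{1/2}$. Hence
$$
\cD\chi_a\le-A\chi_a,\qquad|\nabla\chi_a|\le A^{-3}\chi_a,\qquad\Delta_-\chi_a\le A^{-6}\chi_a .
$$
Since $\phi$ is a $\frac14$-weight with $|\nabla\phi|\le\phi/4$, the product $\phi\chi_a$ is also a $\frac14$-weight. We may therefore apply Lemma \ref{lem2} on $[s_1,s_2]$ to
$$
\varphi=\phi\,\min\Big\{1,\ \inf_{a\in\cG}\chi_a\Big\}.
$$
At the time $s_2$ we have $\chi_a\ge r/\ell_*$, so $\varphi=\phi$ on $\{r\ge\ell_*\}$. If $y_3\notin X_s$, then $\varphi\le\ell_*^{-1}e^{5AT}(2D+r)\phi$. If $y_3\in X_s$, we use $\varphi\le\phi$ and apply \eqref{dens2} on consecutive intervals of length $R$. This gives
$$
\int\varphi q\,dy\le NR\big(e^{5GT}/\Lambda+e^{5AT}D/\ell_*\big).
$$
By Lemmas \ref{lem2} and \ref{lem4},
$$
\int_{\{r\ge\ell_*\}}\phi\,\cE(s_2,y)\,dy\le NR\big(e^{-T/4}+e^{5GT}/\Lambda+e^{5AT}D/\ell_*\big)+N .
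$$
Choose first $T$, then $\Lambda$, which determines $A$ and $D$, and then $\ell_*$, so that the coefficient of $R$ is at most $\e$. None of these choices depends on $L$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $\e\in(0,1)$ be a number to be fixed below, and take $T$ and $\ell_*$ from Lemma \ref{lem7}. For $L\ge4$, the function
\begin{equation}\label{theta}
\Theta(s)=\sup\Big\{\frac{|U(s,y)-U(s,Y)|}{L+|y-Y|}:\ y\in\R^3,\ Y\text{ on the axis}\Big\}
\end{equation}
is continuous, and \eqref{HL} means that $\Theta\le1/4$. Since $U$ is bounded on $[s_0,s_0+T]\times\R^3$, we have $\Theta\le1/8$ on $[s_0,s_0+T]$ if $L$ is large.

Suppose that $s_2\ge s_0+T$ and $\Theta\le1/4$ on $[s_0,s_2]$. Given $y$ and $Y$, let $R=L+|y-Y|$. Split $B(Y,2R)$ into the parts where $r<\ell_*$ and where $r\ge\ell_*$. We apply Lemma \ref{lem3}(i) to each of them, using Lemma \ref{lem4} for the first and Lemma \ref{lem7} for the second. At the time $s_2$ this gives
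$$
I_{B(Y,2R)}\le N(\ell_*R)^{1/2}+N\e^{1/2}R .
$$
By \eqref{osc} and Lemma \ref{lem4},
$$
|U(s_2,y)-U(s_2,Y)|\le N\e^{1/2}R+N(\ell_*R)^{1/2}+NR^{2/3},
$$
where $N$ is independent of $\e$ and $L$. Fix $\e$ so that $N\e^{1/2}\le1/16$. Then take $L$ so large that the last two terms add up to at most $R/16$ for all $R\ge L$. We conclude that $\Theta(s_2)\le1/8$.

By continuity, \eqref{HL} holds for all $s\ge s_0$ with this fixed $L$. Lemma \ref{lem5} shows that $z_*$ is regular, which is a contradiction.
\end{proof}

\section{A regularity criterion in terms of the vorticity}\label{sec4}

A bound on $\omega^\theta$ does not directly bound $u^r/r$, because the Biot-Savart law loses a logarithm. On the other hand, it excludes thin rings at once, so Lemmas \ref{lem6} and \ref{lem7} are not needed. The size of $L$ is then polynomial in the bound, which leaves room for the double logarithm in \eqref{hyp2}.

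\begin{proof}[Proof of Theorem \ref{thm2}]
Let $s_*$ be large. By \eqref{hyp2} and \eqref{force}, on $[s_0,s_*]$ we have
$$
r|w|+|\curl U|\le P,\qquad\text{where }P=N_0(\log s_*)^{1/100}\ge2
$$
and $N_0$ does not depend on $s_*$. This is also true when $t_*<0$, since $\omega^\theta$ is then bounded for $t\le t_*$.

Suppose that \eqref{HL} holds on $[s_0,s_1]$ for some $s_1\le s_*$. Fix a time in this interval and a point $Y$ of the axis. In $B(Y,2L)$, write $U-U(Y)=U_1+U_2$, where $U_1$ is the Biot-Savart integral of $1_{B(Y,2L)}\curl U$. The usual kernel estimates give $|U_1|\le NPL$ and
$$
|U_1(y)-U_1(Y)|\le NP|y-Y|\log\frac{2L}{|y-Y|}\qquad\text{for }|y-Y|\le L .
$$
The field $U_2$ is harmonic in $B(Y,2L)$, and it is bounded there by $NPL$ because of \eqref{HL}. Hence $|\nabla U_2|\le NP$ in $B(Y,L)$. Taking for $Y$ the projection of $y$ to the axis, we get $|U^r|\le NPr\log(2L/r)$ for $r\le L$. For $r\ge L$ we have $|U^r|\le r/2$ by \eqref{HL}. Thus \eqref{one} holds on $[s_0,s_1]$ with $G=NP\log L$.

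By Lemma \ref{lem4}, $\int\phi_{R,Y}\cE\le MR$ for all $R\ge L$, where $M=N(P\log L)^{12}$. We apply \eqref{osc} and Lemma \ref{lem3}(iii) with $R=L+|y-Y|$ to obtain
$$
|U(s_1,y)-U(s_1,Y)|\le NP^{1/4}M^{1/2}R^{3/4}+N(MR)^{2/3}+N\le N(P\log L)^8R^{3/4}.
$$
The right-hand side is at most $R/8$ if $L=N_1P^{33}$ and $N_1=N_1(K)$ is large. By \eqref{data}, we may also assume that the function $\Theta$ in \eqref{theta} satisfies $\Theta(s_0)\le1/8$. By continuity, \eqref{HL} holds on $[s_0,s_*]$ with
$$
L=N_1N_0^{33}(\log s_*)^{33/100}.
$$
This is at most $(\log s_*)^{1/3}$ when $s_*$ is large. By Lemma \ref{lem5}, $z_*$ is regular, which is a contradiction.
\end{proof}

\appendix
\section{The whole space and the no-slip pipe}\label{app}

\begin{proof}[Proof of Corollary \ref{cor}]
By the energy identity, $u\cdot\nabla u\in L^t_{3/2}L^x_{9/8}$ up to the time $T^*$. The coercive estimate for the Stokes system shows that $\partial_tu$, $\nabla^2u$, and $\nabla p$ belong to the same space on $(T^*/2,T^*)$. Since $u$ is smooth before $T^*$, the pair $(u,p)$ is a suitable weak solution in every interior cylinder with top at $T^*$. In the pipe it is also a boundary suitable weak solution in the sense of \cite{SSS}.

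In the pipe, the singular points on the wall form a set of zero one-dimensional parabolic Hausdorff measure \cite{SSS}. This set is invariant under rotations about the axis, so it is empty. In $\R^3$, we have $u\in L_3$ and $p\in L_{3/2}$ on $(T^*/2,T^*)\times\R^3$. The $\e$-regularity criterion of \cite{CKN} then bounds $u$ for large $|x|$ and $t$ near $T^*$. In both cases, the unboundedness of $u$ implies that there is an interior singular point at the time $T^*$, and by (a) it lies on the axis.

Translate this point to the origin and rescale so that $Q$ lies in the domain of the solution. If the first upper limit in the corollary were finite, then \eqref{hyp1} would hold. If the second were finite, then \eqref{hyp2} would hold. This contradicts Theorem \ref{thm1} or Theorem \ref{thm2}, respectively.
\end{proof}

\end{document}
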